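\documentclass[11pt,leqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\sgn}{sgn}
\def\R{\mathbf R}
\def\eps{\varepsilon}
\def\les{\lesssim}
\def\tW{\widetilde W}
\def\hW{\widehat W}
\def\jr{\langle r\rangle}

\begin{document}
\title{Blow-up with bounded slope for the Muskat equation in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth graphs evolving by the one-phase Hele-Shaw equation obey a maximum principle for the slope and remain smooth. For the two-phase Muskat equation, a central question is whether a bound on the slope prevents singularities. We prove that it does not, in every sufficiently large dimension $d$. We construct a solution with Schwartz initial data whose slope stays below $L/\sqrt d$, with $L$ independent of $d$, and whose curvature blows up in finite time. The singularity is asymptotically self-similar and forms in the stable regime, with no boundary, forcing or viscosity contrast. The profile comes from a Volterra equation which governs radial solutions in infinite dimension. Its smoothness is equivalent to the vanishing of an exponentially small quantity, which we show to change sign.
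\end{abstract}
\maketitle

\section{Introduction}

Consider two incompressible fluids of equal viscosity filling a porous medium $\R^d\times\R$. They are separated by a graph $y=f(t,X)$, with the heavier fluid below. The velocity obeys Darcy's law and transports the interface. After normalizing the physical constants, one obtains the Muskat equation (see \cite{CG,Cam2})
\begin{equation}\label{M}
\partial_tf=\frac{\Gamma(\frac{d+1}2)}{\pi^{\frac{d+1}2}}\ \mathrm{pv}\!\int_{\R^d}
\frac{f(X+Y)-f(X)-Y\cdot\nabla f(X)}{\big(|Y|^2+(f(X+Y)-f(X))^2\big)^{\frac{d+1}2}}\,dY .
\end{equation}
It is locally well-posed in $H^s(\R^d)$ for $s>1+d/2$ (Nguyen and Pausader \cite{NP}, Matioc and Prokert \cite{MP}). Its scaling preserves $\|\nabla f\|_{L^\infty}$.

If the upper fluid is removed, one gets the Hele-Shaw equation $\partial_th+G(h)h=0$. There the slope satisfies a maximum principle \cite{Kim,CGS}. Alazard, Meunier and Smets \cite{AMS} found further maximum principles and Lyapunov functionals, which control the time derivative and the Rayleigh--Taylor coefficient. Dong, Gancedo and Nguyen \cite{DGN} then obtained global Lipschitz solutions, and Alazard and Koch \cite{AK} proved that smooth graphs stay smooth for all time, in any dimension.

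The global theory of \eqref{M} is also organized around the slope. Solutions are global and regular if the initial slope is below $1$ for $d=1$, or below $1/\sqrt5$ for $d=2$ (Cameron \cite{Cam1,Cam2}). The singularities of Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL,CCFG} require the interface to overturn. Those of Zlato\v s \cite{Z} occur in the stable regime, but rely on an impermeable bottom. The self-similar solutions of \cite{GGNP,Na} describe the smoothing of a corner or of a cone. For $d=1$, Constantin, Gancedo, Shvydkoy and Vicol \cite{CGSV} proved that a solution stays smooth as long as its slope is bounded and uniformly continuous. They conjectured that the optimal theory should involve only the bound on the slope.

The goal of this paper is to show that the analogous continuation criterion is false in high dimension.

\section{Main results}

\subsection{Blow-up with bounded slope}

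\begin{theo}\label{T1}
There exist $L>0$ and $d_0$ such that, for every $d\ge d_0$, equation \eqref{M} has a radial solution $f\in C^1([0,1);H^\infty(\R^d))$, with $f(0,\cdot)$ in the Schwartz class, satisfying
$$
\|\nabla f(t)\|_{L^\infty}\le\frac L{\sqrt d},\qquad
\frac{c_d}{1-t}\le\|\nabla^2f(t)\|_{L^\infty}\le\frac{C_d}{1-t}\qquad(0\le t<1),
$$
for some $c_d,C_d>0$. As $t\to1$, $\nabla f(t,(1-t)X)$ converges locally uniformly to $\nabla\mathsf F_d(X)$, where $\mathsf F_d$ is radial, analytic, Lipschitz and not constant. Moreover $\nabla\mathsf F_d(X/(1-t))$ solves the equation obtained by differentiating \eqref{M}.
\end{theo}

\begin{rema}
$i)$ The slope is arbitrarily small when $d$ is large. Cameron \cite{Cam2} proved a comparison principle for slopes below $(2d+1)^{-1/2}$. Singularities therefore appear within a fixed multiple of that threshold.

$ii)$ The integer $d_0$ is not explicit, and the cases $d=1,2$ are not settled here.
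\end{rema}

\subsection{The equation in infinite dimension}
Write a radial function as $\mathsf f(r)$ with $r=|X|/\sqrt{2d}$. In polar coordinates, the right-hand side of \eqref{M} is
\begin{equation}\label{Md}
\mathcal M_d[\mathsf f](r)=\frac{c'_d}2\,\mathbf E\int_0^\infty\sum_\pm\big(z_\pm\mp\omega\mathsf f'(r)\big)E_d(z_\pm)\frac{dt}t,
\qquad z_\pm=\frac{\mathsf f(r_\pm)-\mathsf f(r)}t .
\end{equation}
Here $r_\pm^2=r^2\pm2\omega rt+t^2$, $E_d(z)=(1+z^2/2d)^{-(d+1)/2}$ and $c'_d\to\pi^{-1/2}$. The variable $\omega$ is one coordinate of a uniform point of the unit sphere. We define $\mathcal M_\infty$ by taking $\omega=0$ and $E_\infty(z)=e^{-z^2/4}$.

Let $\mathsf f(r)=F(x)$ with $x=r^2$, and suppose that $F-\alpha\sqrt x$ and $x\partial_x(F-\alpha\sqrt x)$ are $O(x^{1/3})$ at infinity. Set $z=(F(x')-F(x))/\sqrt{x'-x}$. Since $e^{-z^2/4}dz$ is exact, $\mathcal M_\infty$ agrees, up to a divergent additive constant, with
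$$
U[F](x)=\frac1{\sqrt\pi}\int_0^\infty\Big(1_{x'>x}\frac{F'(x')e^{-z^2/4}}{\sqrt{x'-x}}-1_{x'>1}\frac{\alpha e^{-\alpha^2/4}}{2x'}\Big)dx' .
$$
The equation for backward self-similar profiles is therefore
\begin{equation}\label{P}
2xF'-F=U[F].
\end{equation}
This is a Volterra equation. It has one solution $F_\alpha$ on $(0,\infty)$ for each $\alpha$, and the issue is its behavior at $x=0$.

\begin{theo}\label{T2}
There is a sequence $\alpha_j\downarrow0$ such that $F_{\alpha_j}$ is analytic on $[0,\infty)$.
\end{theo}

\subsection{Strategy}
For small $\alpha$, the function $F_\alpha$ is almost flat down to a small value $x_1$. It then follows the thin cone $-2+2\sqrt{x/x_1}$. The flat part creates a strain of size $\alpha$, which determines a rounding of the vertex into a hyperboloid. The junction between the two parts emits a damped wave towards the vertex. The profile is smooth when this wave arrives with the right phase.

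We solve \eqref{P} in a complex domain, up to a one-dimensional defect $D(\alpha)$. We then compute $D(\alpha)$ by means of an exact solution of the adjoint equation.

The transition from the plane to the cone turns out to be governed by a free boundary model of gasless combustion with linear kinetics (see \cite{MS,FKRT}). The use of complex paths to capture exponentially small terms comes from the theory of delayed bifurcation \cite{Ne} and from selection problems \cite{KS,XT}. The passage from a profile to decaying data along a stable manifold is a standard idea, see for instance \cite{CRS}.

\subsection{Organisation of the paper}
Section~\ref{S3} describes the transition. The problem with a defect is solved in Section~\ref{S4}. The adjoint solution is built in Section~\ref{S5}, and Theorem~\ref{T2} is proved in Section~\ref{S6}. Sections~\ref{S7} and~\ref{S8} deduce Theorem~\ref{T1}.

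\section{From the flat region to the cone}\label{S3}

We begin with the region where \eqref{P} is almost linear. For the equation linearized at $0$, an integration by parts shows that $2xF'$ equals
$$
V_0(x)=\frac{2\alpha x}{\sqrt\pi}\int_0^\infty e^{k-k^2x}dk,\qquad V_0(x)\sim2\alpha\sqrt x\,e^{1/4x}\quad(x\to0).
$$

\begin{lemm}\label{Lout}
$i)$ For each $\alpha$, \eqref{P} has a unique solution $F_\alpha$ on $(0,\infty)$. It depends analytically on $\alpha$. The linearization at $F_\alpha$, with $\alpha$ fixed, is injective. For each $x_2>0$, $F_\alpha$ is holomorphic in a sector $|x|>x_2$, $|\arg x|<c$, where $2\sqrt xF_\alpha'=\alpha+O(|x|^{-1/2})$.

$ii)$ If $\alpha>0$, $x\le1$ and $V_0(x)\le c$, then $2xF'_\alpha=V_0+O(V_0^3)$ and $F_\alpha=O(xV_0)$.
\end{lemm}

\begin{proof}
$i)$ Up to the constant in $F$, the equation is equivalent to
$$
F'(x)=\frac\alpha{2\sqrt x}+\frac1{4\sqrt x}\int_x^\infty\big(U(x)-U(x')\big)x'^{-3/2}dx' .
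$$
If $F'=O(x^{-1/2})$, possibly with complex values, then $|U(x)-U(x')|\les1+\log(x'/x)$. The last term is thus $O(1/x)$. It is holomorphic in $F'$, so Cauchy's inequality gives a contraction near infinity. On compact intervals, \eqref{P} is a weakly singular Volterra equation of the second kind for $F'$, with linear growth for real $F$. This gives existence, uniqueness, injectivity and analytic dependence on parameters. Finally, $\lambda^{-1}F_\alpha(\lambda^2x)$ solves $\lambda(2xF'-F)=U[F]$ modulo constants. Analyticity in $\lambda$ gives the sector.

$ii)$ For $x$ larger than a fixed small $x_2$, the estimate follows from analyticity and oddness in $\alpha$. For $x\le x_2$ we use a continuity argument. If $|2xF'|\le2V_0$, then $|z|\les V_0(x)$, so the nonlinear part of $U$ is $O(V_0^3)$. On the other hand,
$$
\int_x^{x_2}\Big(1+\frac1{\sqrt{\pi(x'-x)}}\Big)\frac{V_0(x')^3}{2x'}dx'\le\big(3^{-1/2}+o_{x_2\to0}(1)\big)V_0(x)^3,
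$$
so the linear terms in the equation for $2xF'-V_0$ can be absorbed.
\end{proof}

Define the small number $x_1$ by $V_0(x_1)=1$, and set $M=1/(2x_1)$. Then
\begin{equation}\label{alpha}
\alpha\asymp\sqrt M\,e^{-M/2}.
\end{equation}
By Lemma~\ref{Lout} and Gronwall's lemma, $-MF_\alpha(x_1-\sigma/M^2)$ converges in $C^1_{\rm loc}(\R)$, as $\alpha\to0$, to the solution $\Psi$ of
$$
\dot\Psi(\sigma)=V(\sigma)=\Theta(\sigma,\Psi(\sigma)),\qquad
\Theta(\sigma,y)=\int_0^\infty\frac{V(\sigma-h)}{\sqrt{\pi h}}e^{-(y-\Psi(\sigma-h))^2/4h}dh,
$$
with $\Psi(-\infty)=0$ and $V=e^\sigma+O(e^{3\sigma})$ at $-\infty$. Uniqueness follows from the absorption argument just used. The function $V$ is smooth and positive.

\begin{lemm}\label{Ltrans}
As $\sigma\to+\infty$, $V\to2$ and $\Psi-2\sigma$ remains bounded.
\end{lemm}

\begin{proof}
Off the front $y=\Psi$, $\Theta$ solves the heat equation. Across the front, $[\Theta_y]=-2V$. Set $\xi=y-\Psi$, $\beta=-\Theta_y/\Theta$ and $b=\beta-\sgn\xi$. Then $b$ is continuous. Differentiating $\log\Theta$ along both sides of the front gives the jump condition in
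$$
b_\sigma-b_{yy}+2\beta b_y=0,\qquad[b_y]=4b-2V .
$$
In the integral defining $\Theta$, we have $\Psi(\sigma)-\Psi(\sigma-h)\les e^\sigma\min(1,h)$, and $|\xi|\min(1,1/h)\les1+|\sqrt h-|\xi|/2\sqrt h|$. Hence $b$ and $\Theta e^{|\xi|-\sigma}$ are bounded when $\sigma$ is bounded above, and $b\to0$ uniformly as $\sigma\to-\infty$.

The function $m=b-\Theta/3$ satisfies $m_\sigma-m_{yy}+2\beta m_y=\frac23\beta^2\Theta$ and $[m_y]=4m$. So $m\ge0$ by the maximum principle. When $V$ reaches a new maximum, $\Theta$ is maximal on the front, which forces $b\le1$ there. Thus $V\le3$. The maximum principle then gives $0\le b\le3/2$.

Introduce the probability measure $d\nu=e^{-2|\xi|}d\xi$, and define $Q$ by $\log Q=\int(\log\Theta+|\xi|)d\nu$. Integrating by parts, we find
$$
\log\frac QV=-\frac12\int b\sgn\xi\,d\nu,\qquad
\frac{\dot Q}Q=1+\int(b^2-Vb)\,d\nu\ge1-\frac{V^2}4+4\log^2\frac QV,
$$
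where we used Bessel's inequality for the pair $1,\sgn\xi$. In particular $Q\le3e^{3/8}$, so the logarithmic mean of $Q$ and $V$ is below $3.7$. Consequently
$$
\frac d{d\sigma}\Big(\Psi-2\sigma-\frac2Q\Big)\ge\frac{(Q-2)^2-(Q-V)^2+16\log^2(Q/V)}{2Q}\ge c(V-2)^2 .
$$
This bounds $\Psi-2\sigma$ from below.

Since $e^{-y^2/4h}\le e^{h-y}$ and $\Theta(0,y)\les e^{-y}$, the function $Z=Ve^{\Psi-2\sigma}$ satisfies
$$
Z(\sigma)\le\int_0^\sigma\frac{e^{-h}}{\sqrt{\pi h}}Z(\sigma-h)\,dh+Ce^{-\sigma}.
$$
The solution of the corresponding equation is $C(2-\erfc\sqrt\sigma)$, so $Z\le2C$. Hence $\Psi-2\sigma$ is bounded above, and $V-2\in L^2(0,\infty)$. Since $\Theta$ is uniformly H\"older continuous, $V\to2$.
\end{proof}

\section{The profile equation with a defect}\label{S4}

In this section we continue $F_\alpha$ to the origin, at the price of a one-dimensional error.

We let $M$ range over $[M_0,M_0+C_0]$, where $C_0$ is an absolute constant fixed in Section~\ref{S6}. Small constants $\eta,\eps_1,\mu_0,\eps$ and large constants $R,M_0$ are chosen in this order. In this section, implicit constants do not depend on $\eps$, $R$ or $M$. A quantity is called \emph{negligible} if it is $O(e^{-5M/4})$.

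\subsection{Change of variables}
Set
$$
x_0=x_1-\frac R{M^2},\qquad\beta_0=1+\frac1{4M}+\frac{F_\alpha(x_0)}2,\qquad N=\frac{\beta_0^2}{2x_0}.
$$
Lemma~\ref{Ltrans} gives $N=M+O(1)$. We keep $F=F_\alpha$ for $x\ge x_0$. For $x\le x_0$ we write
$$
\rho^2=l+(1-l)\frac x{x_0},\qquad F=F_\alpha(x_0)+2\beta(G-1),\qquad G=\rho+\int_1^\rho q,\qquad\beta=\frac{\beta_0}{\sqrt{1-l}} .
$$
Thus $q=0$ is a hyperboloid. The unknowns are the function $q$ and the number $l$, with
$$
\Big|\frac l{l_0}-1\Big|\le\frac1{10},\qquad l_0=\frac{c_0\alpha}{8N^2},\qquad c_0=\int_0^\infty\frac{V_0(x)e^{-1/x}}{2\sqrt\pi\,\alpha\,x^{5/2}}dx>0 .
$$
We use the notation
$$
\rho=e^{-\zeta},\quad\mu=|\rho|=e^{-s},\quad\sigma=N\zeta,\quad\xi=4N\rho,\quad\tau=\zeta-\zeta',\quad h=N\tau,\quad u^2=\tanh\frac\tau2 .
$$
The integration point $\zeta'$ is called the source.

Extend $q$ by $0$ to $\zeta'\in[-2,0]$; we call this piece the auxiliary cone. Let $\bar q$ be the mean of $q$ between $\rho$ and $\rho'$, and set
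$$
\mathcal U[q]=\int_{-2}^\zeta(1+q(\zeta'))A(\tau,1+\bar q)\,d\zeta',\qquad
A(\tau,p)=\sqrt{\frac{2N}{\pi(1-e^{-2\tau})}}\,e^{-2Np^2u^2}.
$$
Then $\frac12U[F]=\mathcal U[q]+P(\rho,G)$. Here $P(\rho,y)$ is the contribution of the sources $x'\ge x_0$, including the counterterm, minus that of the auxiliary cone.

A constant slope $p$ gives, up to a negligible error, the constant
$$
\mathsf u(p)=\int_0^2pA(\tau,p)\,d\tau=1+\frac1{4Np^2}+O(N^{-2}).
$$
Up to a negligible error, the differential of $\mathcal U$ at $0$ is $K*q=\int_0^\zeta K(\tau)q(\zeta')d\zeta'$. With $I=\int_u^1e^{-2Nv^2}dv$, a direct computation gives
$$
K=A(\tau,1)-4N\sqrt{\frac{2N}\pi}\,e^\tau I=e^{2\tau}J'(\tau),\qquad
J=2\sqrt{\frac{2N}\pi}\,\frac{ue^{-2Nu^2}-4Nu^2I}{1+u^2}.
$$
Set $\mathcal N(q)=\mathcal U[q]-\mathsf u(1)-K*q$, $b=\rho-l/\rho$ and $\chi=(1-\rho)\xi^{-1/2}$. The equation
\begin{equation}\label{PD}
2xF'-F-U[F]=2D\chi\,1_{x\le x_0}
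\end{equation}
then becomes
\begin{equation}\label{Eq}
\mathcal Lq:=\beta\Big(bq-\int_1^\rho q\Big)-K*q=\gamma_0+\mathcal N(q)+P(\rho,G)+\frac{\beta l}\rho+D\chi .
\end{equation}
The constant $\gamma_0$ is $o(1/N)$, by the choice of $\beta_0$.

We also need $\Pi q=4N(e^{2\tau}J)*q$, which satisfies $4NK*q=(\partial_\zeta-2)\Pi q$. As $N\to\infty$ with $h$ fixed, $K/N$ and $J$ converge to
$$
K_0=\frac{e^{-h}}{\sqrt{\pi h}}-2\erfc\sqrt h,\qquad J_0=2\sqrt{h/\pi}\,e^{-h}-2h\erfc\sqrt h .
$$
We write the Laplace variable dual to $h$ as $k^2-1$. The symbols of $K_0$ and $J_0$ are then
$$
\boldsymbol\rho(k)=\frac{k-1}{k(k+1)}\qquad\text{and}\qquad\frac1{k(k+1)^2}.
$$

\subsection{The domain and the weights}
The map $\boldsymbol\rho$ sends the quarter disc $|k|<1$, $0<\arg k<\pi/2$, conformally onto the region $|\arcsin\tanh s|<\arg\rho<\pi$. Let $k(\rho)$ be its inverse, continued slightly across the boundary. Then $k(0)=1$ and $k(1)=i$. Set
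$$
S=\frac{k^2}2-2k-\log k+\frac32,\qquad H=\RE S .
$$
One has $dS/d\zeta=k^2-1$, so $H$ increases with $\arg\rho$. Moreover
\begin{equation}\label{Sexp}
S=1-i\Big(2+\frac\pi2\Big)-2\zeta+\frac{i-1}2\zeta^2+O(\zeta^3),\qquad S=-4\rho+O(\rho^2).
\end{equation}
The arc $|k|=1$ corresponds to $\arg\rho=\arcsin\tanh s$. On it $H=\mathsf m^2$, where $\mathsf m=2\mu^2/(1+\mu^2)$.

Let $\zeta_e=\frac12\log(4/\min l_0)+2/\eta=N/4+O(\log N)$. Define the paths $\Gamma_\pm$ by
$$
\pm\arg\rho=\min\Big\{\big((1+\eta)\arcsin\tanh s-M_0^{-1/2}\big)_+,\ \eta(\zeta_e-s)\Big\},\qquad0\le s\le\zeta_e .
$$
They share a real segment $0\le\sigma\le\sigma_1$, with $\sigma_1\asymp\sqrt N$, which we call the stem. They then bound a convex domain $\Omega$ of the $\zeta$-plane. This domain contains exactly one zero of $b$, namely $\rho=\sqrt l$, which is the point $x=0$. Let $\mathcal C$ be the space of continuous functions on the union of the stem and $\overline\Omega$ that are holomorphic in $\Omega$.

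Set $w=\frac12-\frac12\mathsf m^2+\eps_1(1-\mu)^2$ and $\kappa=\alpha\eps^{-3/2}$. Our weights are
$$
W_1=\frac{e^{-Nw}}{\sqrt{1+|\sigma|}},\qquad W_2=\kappa\Big(|\xi|+\frac1{|\xi|}\Big),\qquad W=W_1+W_2,\qquad\tW=\Big(\mu+\frac1N\Big)W .
$$
We choose $\eps_1$ and $\mu_0$ so that the root of $w=1/2$ lies in $(2\mu_0,1/8)$. Then $W_1/W_2$ is exponentially small for $\mu\le2\mu_0$.

On the curve $\arg\rho=(1+\eta)\arcsin\tanh s$ one has $H=\mathsf m^2+\eta\mu B(\mu,\eta)$, where $B\ge0$ is smooth and $B(0,0)=2\pi$. For $\eps_1\ll\eta\ll1$, it follows that along $\Gamma_+$
\begin{equation}\label{Hw}
\frac{d(H+w)}{d\mu}\ge c\ \ (\mu\ge\mu_0/2),\qquad H+2w\ge1+2\eps_1(1-\mu)^2-\frac CN,\qquad H\ge c\mu-\frac CN .
\end{equation}

Next, $\RE\tanh\frac\tau2\ge\tanh\frac{s-s'}2=\frac{\mu'-\mu}{\mu'+\mu}$, and $|w'|\le1+2\eps_1(1-\mu)$. Hence
$$
2\tanh\tfrac{s-s'}2-w(\mu)+w(\mu')\ge\tfrac34(1-\mu)\tanh\tfrac{s-s'}2 .
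$$
Therefore, if $\zeta'$ precedes $\zeta$ on $\Gamma_\pm$ and $j=1,2$,
\begin{equation}\label{gap}
e^{2(s-s')-2N\tanh\frac{s-s'}2}\,W_j(\zeta')\les W_j(\zeta)\Big(\frac{1+|\sigma|}{1+|\sigma'|}\Big)^{1/2}e^{-cN\min(1,s)\min(1,s-s')}.
\end{equation}
Similarly, a bounded density on the auxiliary cone, integrated against $A(\tau,1)$ or $K$, contributes $O(W_1)$.

For $q\in\mathcal C$ we set
$$
\|q\|=\max_\pm\inf_{\nu_\pm\in\mathbf C}\Big(N|\nu_\pm|+\sup_{\Gamma_\pm}\frac{|q-\nu_\pm|}W\Big).
$$
For right-hand sides, $\|g\|_*$ is the infimum of the numbers $C$ such that, on each $\Gamma_\pm$,
$$
g=\gamma_\pm+a_\pm e^{-\sigma}+g_\pm,\qquad N|\gamma_\pm|+|a_\pm|\le C,\qquad|g_\pm|+1_{\mu\le2\mu_0}|\partial_\sigma g_\pm|\le C\tW,
$$
with constants $\gamma_\pm$ and $a_\pm$.

\subsection{The linear problem}

\begin{prop}\label{Plin}
For each $g\in\mathcal C$ there is a unique $(q,l',D)\in\mathcal C\times\mathbf C^2$ such that
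$$
\mathcal Lq=g+\beta l'/\rho+D\chi,\qquad\partial_\zeta\Pi q(\zeta_e)=0 .
$$
It satisfies $\|q\|\les\|g\|_*$ and
\begin{equation}\label{solv}
4Nl'\pm i\frac{\sqrt\pi}4D+\int_{\Gamma_\pm\cap\{\mu\le\mu_0\}}\xi(\xi+2)e^\xi g_\pm\,d\xi=o\Big(\frac\kappa N\Big)\|g\|_* .
\end{equation}
\end{prop}

\begin{proof}
The operator $\mathcal L$ is a compact perturbation of multiplication by $\beta b$, so it has index $-1$. The full problem thus has index $0$, and it suffices to prove the estimates a priori. Set $\mathsf p=(N^2|l'|+N|D|)/\kappa$ and $\mathsf n=\|g\|_*+\mathsf p$. We work on $\Gamma_+$; the other side is symmetric.

By Cauchy's theorem, convolutions along $\Gamma_+$ compose according to their symbols. The kernel of $(k-a)^{-1}$ is $e^{-h}\big((\pi h)^{-1/2}+ae^{a^2h}\erfc(-a\sqrt h)\big)$. It is bounded by
\begin{equation}\label{ker}
C|e^{-h}|\Big(\frac{|h|^{-1/2}}{1+|a^2h|}+|ae^{a^2h}|\,1_{\RE(a\sqrt h)>0}\Big).
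\end{equation}
Given a base point $\rho_*\in\Gamma_+$, define $\nu$ by $(\beta\rho_*-\mathsf u'(1))\nu=\gamma_++\beta\int_1^{\rho_*}q$. Then $\tilde q=q-\nu$ and $\phi=\int_{\rho_*}^\rho\tilde q$ satisfy
\begin{equation}\label{red}
\beta(b\tilde q-\phi)-K*\tilde q=\tilde g:=g-\gamma_++\beta\frac{l'+\nu l}\rho+D\chi+\nu\big(K*1-\mathsf u'(1)\big).
\end{equation}
The terms containing $\nu$ are $O(|\nu|\tW)$, and $|\nu|\les|\gamma_+|+|\int_1^{\rho_*}\tilde q|$.

\smallskip
\emph{Step 1: the range $\mu\ge\mu_0/2$.} Take for $\rho_*$ the point where $W_1=W_2$, and call $\nu_*$ the corresponding constant. The difference $K/N-K_0$ is bounded by $C|h|^{-1/2}(|h|/N+|h|^3/N^2)e^{-2N\tanh((s-s')/2)}$. By \eqref{gap}, it has norm $O(N^{-1/4})$ for the weight $W$. We may thus replace $K$ by $K_0$, and $\beta b$ by $\rho$.

Cut this part of $\Gamma_+$ into a fixed number of short arcs, and freeze $\rho$ at the start of each. The frozen resolvent has symbol
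$$
\frac{k(k+1)}{\rho(k-k_1)(k-k_2)},\qquad k_1=k(\rho),\quad k_2=\frac{k_1+1}{k_1-1}.
$$
Here $\arg k_2=-\pi/2+O(\eta)$ and $|\arg h|\le\pi/4+\eta$. So the exponential attached to $k_2$ in \eqref{ker} decays. The exponential attached to $k_1$ decays faster than $W$, by the first inequality in \eqref{Hw}. The resolvent is therefore uniformly bounded for the weight $W$. On the first arc it maps $e^{-\sigma}$ to the kernel of $\frac1k+\frac{1-k}{k^2+1}$, which is $O(W_1)$.

The error made by freezing is absorbed because the arcs are short. Earlier arcs contribute bounded terms, by \eqref{gap}. Before $\rho_*$, the term $\phi$ has relative size $O(1/N)$. After $\rho_*$, it is a Volterra term and is absorbed arc by arc. We obtain
\begin{equation}\label{step1}
N|\nu_*|+\sup_{\mu\ge\mu_0/2}|q-\nu_*|/W\le C(\mu_0)\,\mathsf n .
\end{equation}

\emph{Step 2: comparison of $\tilde q$ and $\Pi\tilde q$.} Now take the base point with $|\xi|=1$, and set $m=\sup_{\mu\le2\mu_0}|\tilde q|/W$. In what follows, constants do not depend on $\mu_0$. By \eqref{gap} and \eqref{step1}, sources with $\mu'\ge3\mu_0/2$ have an exponentially small relative effect on the range $\mu\le\mu_0$. We claim that
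\begin{equation}\label{hf}
|\tilde q-\Pi\tilde q|\les(m+\mathsf n)\tW\qquad(\mu\le\mu_0).
\end{equation}
Equation \eqref{red} gives $|\partial_\sigma\Pi\tilde q|\les(m+\mathsf n)\tW$. Let $\mathcal S=K*+\frac14\Pi$. This operator has mass $\frac14+O(1/N)$ and limiting symbol $\mathcal S_0=k/(k+1)^2$. We have
$$
(\mathcal S-\beta b)(\tilde q-\Pi\tilde q)=(\tfrac14-\mathcal S)\Pi\tilde q+\beta(b\,\Pi\tilde q-\phi)-\tilde g .
$$
The right-hand side and its $\sigma$-derivative are $O((m+\mathsf n)\tW)$.

Let $b_0$ be the value of $\beta b$ at the point considered. It is small, $|\arg b_0|\ge1$, and $|\partial_\zeta b|\les|b|$. The roots of $k=b_0(k+1)^2$ are $k_3\sim b_0$ and $1/k_3$, and
$$
\Big(1-\frac{b_0}{\mathcal S_0}\Big)^{-1}=\frac k{k-k_3}\cdot\frac{-1/b_0}{k-1/k_3}.
$$
Since $|\arg h|\les\eta$ here, \eqref{ker} shows that this operator is bounded uniformly in $b_0$. Now $1/\mathcal S_0=k+2+1/k$. Hence $(\mathcal S_0-b_0)^{-1}$ is uniformly bounded from weighted $C^1$ to weighted $L^\infty$, and $b_0(\mathcal S_0-b_0)^{-1}$ is uniformly bounded on weighted $L^\infty$. The second bound shows that freezing $b$ costs $O(mW/N)$. The first shows that replacing $\mathcal S$ by $\mathcal S_0$ costs the same, because $\mathcal S-\mathcal S_0$ is $O(1/N)$ from $L^\infty$ to $C^1$. This proves \eqref{hf}.

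\smallskip
\emph{Step 3: an ordinary differential equation.} Set $\Phi=\int_{\rho_*}^\rho\Pi\tilde q$. By \eqref{hf}, equation \eqref{red} reads
$$
\xi\Phi_{\xi\xi}+(\xi+2)\Phi_\xi-\Phi=\hat g,\qquad|\hat g-\tilde g|\les(\mu+N^{-1/2})(m+\mathsf n)\tW .
$$
Thus $T=(\xi+2)\Phi_\xi-\Phi$ satisfies
\begin{equation}\label{ode}
(\xi^2e^\xi T)_\xi=\xi(\xi+2)e^\xi\hat g,\qquad\Phi=(\xi+2)\int_{\xi_*}^\xi\frac T{(\xi+2)^2}\,d\xi .
\end{equation}
The end condition says that $T-\hat g$ is negligible at $\zeta_e$. We integrate from $\zeta_e$ when $|\xi|\le1$. We integrate from $\mu=\mu_0$ when $|\xi|\ge1$; in that range $d\RE\xi/d|\xi|\le-c$. For $\mu\le\mu_0/2$, this gives $|T|\les(\mathsf n+\mu_0m)\tW$, and hence $|\tilde q|\les(\mathsf n+\mu_0m)W$.

Comparing with \eqref{step1} at $\mu=\mu_0/2$ bounds $\nu-\nu_*$, and yields $m\le C(\mu_0)\mathsf n+C\mu_0m$. So $m\les\mathsf n$ and $\|q\|\les\mathsf n$.

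Finally, integrate the first identity in \eqref{ode} over the whole range $\mu\le\mu_0$. We have $\int_{-\infty}^0(\xi+2)e^\xi d\xi=1$ and $\int_{-\infty}^0\xi^{1/2}(\xi+2)e^\xi d\xi=\pm i\sqrt\pi/4$. This gives \eqref{solv} with an error $o(\kappa/N)\mathsf n$. Using both signs, we get $\mathsf p\les\|g\|_*$, which completes the proof.
\end{proof}

\subsection{The source terms}

\begin{lemm}\label{LN}
If $\|q\|\le\eps$, then $\|\mathcal N(q)\|_*\les\eps^2$.
\end{lemm}

\begin{proof}
On $\Gamma_\pm$, expand $\mathcal U$ around the constant slope $1+\nu_\pm$, with increment $\tilde q=q-\nu_\pm$. The term of order zero is the constant $\mathsf u(1+\nu_\pm)-\mathsf u(1)-\nu_\pm\mathsf u'(1)=O(\eps^2/N^2)$. The linear term has a kernel of relative size $\eps(1+|h|)/N$. By \eqref{gap}, it contributes $O(\eps^2\tW)$.

The increment of the exponent in $A$ is $O(N|\int_\rho^{\rho'}\tilde q|/|\rho'|)$. This is bounded, and it is also at most
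$$
C\eps W_1(\zeta')+C\eps|h|\big(W_2(\zeta)+W_2(\zeta')\big).
$$
The quadratic remainder is thus $O(\eps^2(W_1+W_2^2))$, by \eqref{gap} and the exponential decay of $W_1$ in $\sigma'$.

The singular part $(1+q(\zeta'))(\pi h)^{-1/2}$ of the integrand is linear in $q$, so it cancels in $\mathcal N$. We may therefore differentiate once in $\sigma$ at fixed $\zeta'$. For $\mu\le2\mu_0$ this gives the same bounds.
\end{proof}

\begin{lemm}\label{LP}
$i)$ There are $a\asymp e^{-R}$ and $\delta_R$, tending to $0$ as $R\to\infty$, such that
$$
P(\rho,\rho+\varphi)=ae^{2N\varphi-\sigma}+O(\delta_RW_1)
$$
for $\rho\in\Gamma_\pm$, $\mu\ge1/8$ and $N|\varphi|\le\min(1,|\sigma|)$.

$ii)$ On $|\rho|\le1/7$, $|y|\le1/6$, the function $P/\alpha$ converges uniformly to a holomorphic function $P_0(y)$, and $P_0'(0)=c_0$.
\end{lemm}

\begin{proof}
Consider first the sources $x'\ge x_1$. Put $\lambda=\sqrt{x'/x_1}$ and $\hat\rho=\rho\sqrt{x_0/x_1}$. By Lemma~\ref{Ltrans}, the observation point has height $-2(1-\hat\rho)+O(1/M)$, uniformly in $R$. The sources $x'\ge1$ contribute $O(\alpha)$. By Lemma~\ref{Lout}, the others have height $O(1/M)$, and their integrand is bounded by
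$$
C\sqrt M\,\frac{|e^{-M\mathcal E_\lambda(\hat\rho)}|}{|\lambda^2-\hat\rho^2|^{1/2}}\,d\lambda,\qquad
\mathcal E_\lambda(\rho)=\frac{1-\lambda^{-2}}2+\frac{2(1-\rho)^2}{\lambda^2-\rho^2}.
$$
Partial fractions give
$$
2\lambda^2\mathcal E_\lambda=1-\lambda^2+(\lambda-1)^2\frac{\lambda+\rho}{\lambda-\rho}+(\lambda+1)^2\frac{\lambda-\rho}{\lambda+\rho}.
$$
Take real parts and apply the Cauchy--Schwarz inequality, using $|\lambda+\rho|^2+|\lambda-\rho|^2=2(\lambda^2+\mu^2)$. Then minimize in $\lambda$. We obtain, for $\mu\le1$,
\begin{equation}\label{E}
\RE\mathcal E_\lambda\ge\frac12+\frac1{2\lambda^2}-\frac{2\mu^2}{\lambda^2+\mu^2}\ge\frac12-\frac12\Big(2-\frac1\mu\Big)_+^2 .
\end{equation}
Since $\mathsf m-2+1/\mu=(1-\mu)^2/(\mu+\mu^3)$, the right-hand side exceeds $w$ for $1/8\le\mu<1$.

It remains to consider small $\zeta$, and then only $\lambda$ near $1$. Write $\lambda=e^{t/M}$ and $\hat\rho=e^{-\hat\sigma/M}$, so that $\hat\sigma=\sigma+R+O(|\sigma|/N)+o(1)$. The partial fraction formula yields
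\begin{equation}\label{Eloc}
M\mathcal E_\lambda=\hat\sigma+\frac{t^2}{t+\hat\sigma}+O\Big(\frac{t(t+|\hat\sigma|)}M+\frac{|\hat\sigma|^3}{M^2}\Big).
\end{equation}
The $O(1/M)$ corrections to the heights, and the correction to $V_0$, multiply the integrand by
$$
a_1e^{2N\varphi}\Big(1+O\Big(e^{-t/2}+\frac{1+t}{|\hat\sigma|}+\frac{|\hat\sigma|}M\Big)\Big),\qquad a_1\asymp1 .
$$
Moreover
$$
\frac1{2\sqrt\pi}\int_0^\infty\frac{e^{-t^2/(t+\hat\sigma)}}{\sqrt{t+\hat\sigma}}\,dt=\frac14+O(|\hat\sigma|^{-1/2}),
$$
and this integral is concentrated on $t\les|\hat\sigma|^{1/2}$. All the errors are bounded by
$$
C|\hat\sigma|^{-1/2}(1+|\hat\sigma|^2/N)^2\,|e^{-\hat\sigma}|\,e^{C|\hat\sigma|^3/N^2}.
$$
This is $O(e^{-R}W_1)$, because $|e^{-\sigma}|\le e^{-Nw-c|\sigma|^2/N}$. We have obtained the main term in $i)$.

The part of the auxiliary cone with $\sigma'\le-R$ contributes $O(e^{-R/2}W_1)$. On $-R\le\sigma'\le0$, we subtract the auxiliary integrand from the true one. The difference is at most $CW_1$ times
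$$
\int_0^Re^{-t/2}(1+t^{-1/2})\big(|V(R-t)-2|+|\Psi(R)-\Psi(R-t)-2t|\big)dt+o(1).
$$
By Lemma~\ref{Ltrans}, this tends to $0$ as $R\to\infty$. This proves $i)$.

In $ii)$, we have $\RE\frac{2(1-y)^2}{\lambda^2-\rho^2}\ge1.3\,\lambda^{-2}$. So the sources $x'\le x_1$ and the auxiliary cone are negligible. For the others, $F'_\alpha/\alpha\les x'^{-1/2}e^{1/4x'}$, while the Gaussian factor is $O(e^{-0.6/x'})$. Dominated convergence gives the limit, with Gaussian factor $e^{-(1-y)^2/x'}$.
\end{proof}

\subsection{The fixed point}

\begin{prop}\label{Pfix}
Equation \eqref{Eq} has a solution $(q,l,D)$, real on the real axis, with $\|q\|\le\eps$ and $|l/l_0-1|\le1/10$. It depends continuously on $\alpha$. The corresponding solution of \eqref{PD} is $C^1$ on $[0,\infty)$ and holomorphic near $x=0$.
\end{prop}

\begin{proof}
Given $(q,l)$, apply Proposition~\ref{Plin} with $g=\gamma_0+\mathcal N(q)+P(\rho,G)$, and call $(q',l',D)$ the result. By Lemmas~\ref{LN} and~\ref{LP},
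$$
\|q'\|\les\eps^2+\delta_R+e^{-R}+\alpha/\kappa\les\eps^{3/2}.
$$
In \eqref{solv}, $P$ contributes $\frac{c_0\alpha}{4N}\int_{-\infty}^0\xi^2(\xi+2)e^\xi d\xi=-\frac{c_0\alpha}{2N}$, up to $o(\alpha/N)$. The term $\mathcal N$ contributes $O(\eps^2\kappa/N)$. Hence $l'=l_0(1+O(\eps^{1/2}))$.

The map $(q,l)\mapsto(q',l')$ is holomorphic and shrinks its domain by a factor $O(\eps^{1/2})$. By Cauchy's inequality, it is a contraction on the half-size ball. Uniqueness gives reality and continuity.
\end{proof}

\begin{rema}\label{Rforce}
Let $\mathsf h$ be a polynomial vanishing at $x_0$. For fixed $\alpha$ and small $\varsigma$, the same contraction solves \eqref{PD} with the additional term $\varsigma\,\mathsf h(x)1_{x\le x_0}$ on the right. It changes $(q,l,D)$ by $O(\varsigma)$.
\end{rema}

\section{An adjoint solution}\label{S5}

The defect $D$ is far smaller than the error in \eqref{solv}. To compute it, we need an exact test function.

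Set $J_*=J-J(\infty)u^5$. The difference $J-J_*$ is $O(\sqrt Ne^{-2N})$, and $J_*=O(e^{-\tau})$ at infinity. Let $\Sigma$ be the union of two sets: the part of $\{\mu\le1\}$ between $\Gamma_+$ and the negative axis, and a small sector $|\zeta|\le c$, $-9\pi/16\le\arg\zeta\le0$.

\begin{prop}\label{Padj}
There is a function $\mathcal Z$, holomorphic for $0\le\arg\rho\le\pi$ and real on the negative axis, such that
\begin{equation}\label{adj}
\int_0^\infty J_*'(\tau)\mathcal Z(\rho e^{-\tau})\,d\tau=\rho\mathcal Z(\rho).
\end{equation}
With $Y=\rho\partial_\rho(\rho^2\mathcal Z)$, the following hold.

$i)$ For bounded $\xi$, $\mathcal Z$ is a real polynomial up to $O((C\mu)^{N-1})$, and $\mathcal Z\to e^\xi$ as $N\to\infty$. Both statements may be differentiated.

$ii)$ On $\Sigma$, $|Y|\les\mu^2(1+|\xi|)^Ce^{-NH}$. For small $\zeta$ in $\Sigma$, $N|\mathcal Z|+|Y|\les Ne^{-NH}$.

$iii)$ For $\zeta=O(N^{-1/2})$, $Y=(1+o(1))Ne^{-NS+r_N}$, where $r_N$ is bounded and continuous in $N$.
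\end{prop}

\begin{proof}
\emph{Step 1: the symbol.} Let $\hat J(n)=\int_0^\infty e^{-n\tau}J_*\,d\tau$, and write $n=N(k^2-1)$. The function $J_*$ is $2\pi i$-periodic in $\RE\tau>0$. Hence, for $\RE\tau_1>0$,
\begin{equation}\label{Jhat}
\hat J(n)=\int_0^{\tau_1}e^{-n\tau}J_*\,d\tau+\frac1{1-e^{2\pi in}}\int_{\tau_1}^{\tau_1-2\pi i}e^{-n\tau}J_*\,d\tau .
\end{equation}
So $\hat J$ is meromorphic, with poles at the negative integers only.

We consider $\RE n\ge-10N$, at distance at least $N^{2/5}$ from $(-\infty,-N]$ and at least $1/4$ from the poles. By symmetry we assume $\IM n\ge0$. Take $|\tau_1|=c\min(1,|k|)$. If $\arg k\le3\pi/8$, take $\arg\tau_1=-\arg k$. Otherwise take $\RE\tau_1=1/N$ and $\IM\tau_1<0$, and reach $\tau_1$ by the ray $\arg\tau=-3\pi/4$ followed by a circular arc. In both cases, everything except the initial ray has relative size $O(e^{-N^{1/20}})$. On that ray we compare $J_*$ with $J_0$, and get
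$$
N\hat J(n)=\frac1{k(k+1)^2}\Big(1+O\Big(\frac1{|n+N|}+\frac N{|n+N|^3}\Big)\Big).
$$

Set $\Lambda(n)=\int_0^n\log(Nk(k+1)^2)\,dn$ and $\mathsf e(n)=-\log\hat J(n)-\Lambda(n)+\Lambda(n-1)$. Define
$$
\mathsf G=e^{\Lambda+\mathsf r},\qquad\mathsf r(n)=\sum_{j\ge1}\big(\mathsf e(j)-\mathsf e(n+j)\big).
$$
Then $\mathsf G(0)=1$ and $\hat J(n)\mathsf G(n)=\mathsf G(n-1)$. By Cauchy's inequality for $\mathsf e'$, the sum differs from the corresponding integral by $O(1)$. The path of that integral can be moved away from $k=0$. Thus $\mathsf r=O(\log(2+|k|))$ for $|k|\ge c$.

\smallskip
\emph{Step 2: definition.} Set
$$
\mathcal Z(\rho)=\frac1{2\pi i}\int_{\RE n=-1/2}\Gamma(-n)\mathsf G(n)(-\rho)^n\,dn .
$$
By Stirling's formula, the integrand is comparable to $(-n)^{-1/2}e^{N\Phi+\mathsf r}$. Viewing $\Phi$ as a function of $k^2$, we have
$$
\Phi=(k^2-1)\Phi'-S(k),\qquad\Phi'=\log(-\rho)-\log(-\boldsymbol\rho(k)),\qquad\Phi''=\frac1{2k^2}+\frac1{k(1-k^2)} .
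$$
The integral converges for $|\arg(-\rho)|<5\pi/4$. The recurrence for $\mathsf G$ gives \eqref{adj}. Moving the contour to the right gives $\sum_{j\le N}\mathsf G(j)\rho^j/j!+O((C\mu)^{N-1})$. Since $\mathsf G(j)\sim(4N)^j$ for fixed $j$, and $\mathsf G(j)\le(CN)^j$, this proves $i)$.

\smallskip
\emph{Step 3: steepest descent.} Let $\rho\in\Sigma$ with $|\xi|\ge1$. The saddle is $k_0=k(\rho)$, where $\Phi=-S$.

If $\arg k_0\le\pi/4$, we use the vertical line through $k_0^2$. On it $0\le\RE k^2\le1$, so $\RE\Phi''\ge0$. Hence $\RE\Phi$ is concave along the line and maximal at the saddle.

If $\theta=\arg k_0\in[\pi/4,\pi/2]$, we use the ray $\arg k=\theta$, $|k|\le3$. Along it $\RE\Phi$ is strictly concave in $|k|^2$, because
$$
\RE(k^4\Phi'')=\frac{|k|^2\cos2\theta}2+\frac{|k|^3\cos3\theta-|k|^5\cos\theta}{|1-k^2|^2}<0 .
$$
We complete this ray by two vertical half-lines in the $k^2$-plane, going down from $0$ and up from $|k|=3$. On the first $\arg(-\boldsymbol\rho(k))>0$, and on the second $\arg(-\boldsymbol\rho(k))<-\pi$. So $\RE\Phi$ decreases along both.

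We make three harmless adjustments. We pass to the right of $k=0$ along a small fixed arc, on which $\RE\Phi$ is still below its saddle value. We cross the real $n$-axis at a half-integer. When the ray is nearly horizontal, we raise it by $2iN^{2/5}$, which is small compared with the Gaussian width $\sqrt N$.

It remains to bound the residues at the poles $-j$ that were crossed. By \eqref{Jhat}, the residue of $\hat J$ at $-j$ is at most $N^C\epsilon_j$, where $\epsilon_j=\inf_{t>0}e^{jt-2N\tanh(t/2)}$ increases with $j$. So the residue of the integrand is at most $N^C\epsilon_je^{N\RE\Phi}$. The logarithmic derivative of $\epsilon_je^{N\RE\Phi}$ with respect to $j$ is $-\log(k\mu)$, which increases with $j$. The maximum is therefore attained at an endpoint. At $j=0$ the value is $e^{-2N}$, whereas $H\le H(-1)<1.7$ on $\Sigma$. At the crossing point, $\epsilon_j\le e^{-cN}$. The residues are thus exponentially smaller than $e^{-NH}$.

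Laplace's method now gives $ii)$; the integral for $Y/\rho^2$ has the extra factor $n+2$. For $iii)$ we use the raised contour of $\rho=1$. Near $n=-2N$ we have $\mathsf r(n)-\mathsf r(n-1)=O(1/N)$ and $\mathsf r'=O(N^{-2/5})$. So $\mathsf r$ is constant up to $o(1)$ on the scale $\sqrt N$, and the Gaussian integral gives $iii)$.
\end{proof}

\section{The defect changes sign}\label{S6}

When $D=0$, the function given by Proposition~\ref{Pfix} is $F_\alpha$. Theorem~\ref{T2} is therefore a consequence of the following result.

\begin{prop}\label{Psign}
If $C_0$ and $M_0$ are large enough, $D$ takes both signs on $[M_0,M_0+C_0]$.
\end{prop}

\begin{proof}
From now on, constants may depend on $\eps$ and $R$. In particular $\kappa^2\asymp Ne^{-N}$, by \eqref{alpha}.

\smallskip
\emph{Step 1: normalization.} We may take $\nu_-=\overline{\nu_+}$. Let $\Delta=|\nu_+-\nu_-|$. On $\partial\Omega$ we have $|(q-\nu_+)(q-\nu_-)|\les W(W+\Delta)$. Consider the real point $s_*=\frac54\log N$, at which $W_*:=W(s_*)\asymp\kappa N^{1/4}$. We have $\log(W/W_*)\le C+|s-s_*|$ for $\mu\le\mu_0$, and $\log(W/W_*)\le CN$ elsewhere. Seen from $s_*$, the set $\{|s-s_*|>t\}$ has harmonic measure $O(e^{-t/(1+\eta)})$. By subharmonicity, $\Delta^2/4\les W_*(W_*+\Delta)$. Hence $\Delta\les\kappa N^{1/4}$.

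We now absorb the factor $1+\RE\nu_+$ into $\beta$ and $\sqrt N$, and redefine the auxiliary cone accordingly. This changes $N$ by $O(\eps)$, and the previous estimates remain valid. After a real translation, $G=\rho+\phi$ with $\partial_\rho\phi=q$ and $\phi(\zeta_e)=0$. On $\Gamma_+$,
$$
|q|\les\hW:=W+\kappa N^{1/4},\qquad|\phi|\les W_1/N+\kappa(1+N\mu^2),
$$
and
\begin{equation}\label{Eq2}
\beta(\rho q-\phi)-K*q=\gamma+\beta l(1+q)/\rho+D\chi+\mathcal N(q)+P(\rho,\rho+\phi).
\end{equation}
The constant $\gamma$ is real. Evaluating at $|\xi|=1$ shows that $\gamma=O(\kappa N^{1/4})$.

We replace $\mathcal Z(\rho)$ by $\mathcal Z(\beta\rho)$ in the definition of $Y$. This is harmless, since $\beta=1+O(1/N)$. Let $Y_0$ be the value of $Y$ at $\zeta=0$. By Proposition~\ref{Padj} and \eqref{Sexp}, $|Y_0|\asymp Ne^{-N}$. Moreover $Y_0$ has a continuous argument equal to $(2+\pi/2)M+O(1)$, with an absolute constant. We fix $C_0$ so that $Y_0$ is real positive for one value of $M$, and real negative for another. It suffices to show that, when $Y_0$ is real, $D$ has the sign of $Y_0$.

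\smallskip
\emph{Step 2: the pairing.} Multiply \eqref{Eq2} by $Y\,d\zeta$ and integrate over $\Gamma_+$. By \eqref{adj}, the left-hand side reduces to a negligible error and two boundary terms. The term at $\zeta=0$ is $-\beta\mathcal Z\phi=O(e^{-N})$. The other is
$$
\int_0^{\zeta_e}q(\zeta')\int_{\zeta_e}^\infty e^{2\tau}J'_*(\tau)Y(\zeta)\,d\zeta\,d\zeta' .
$$
Moving the $\zeta'$-path to the real axis and using Proposition~\ref{Padj}$\,i)$, we see that this term is real up to a negligible error. Also $\IM\int Y\chi\,d\zeta=-(\sqrt\pi+o(1))/(64N^2)$. Thus
\begin{equation}\label{pair}
\frac{\sqrt\pi+o(1)}{64N^2}D=\IM\int_{\Gamma_+}Y\Big(\gamma+\frac{\beta l(1+q)}\rho+\mathcal N+P(\rho,\rho+\phi)\Big)d\zeta+O(e^{-N}).
\end{equation}

In the rest of the proof, primes denote values at the source. The integrand of $\mathcal U$ is
$$
\mathfrak g(\phi,\phi',q')=(1+q')A\Big(\tau,1+\frac{\phi'-\phi}{\rho'-\rho}\Big).
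$$
Let $\mathfrak n$ be $\mathfrak g$ minus its Taylor polynomial of degree one at the origin. Then $\mathcal N=\int\mathfrak n\,d\zeta'$, up to a negligible error. Define
$$
\mathcal N^\flat=\int_{\mu'\ge\mu_0,\ |h|\ge1}\mathfrak n(0,\phi',q')\,d\zeta',\qquad
\mathcal R=\mathcal N-\mathcal N^\flat+P(\rho,\rho+\phi)-1_{|\sigma|\ge1}P(\rho,\rho)+\frac{\beta lq}\rho .
$$
The range $|\sigma|\le1$ contributes $O(e^{-N})$ to \eqref{pair}, and we disregard it.

\smallskip
\emph{Step 3: the term $\mathcal R$.} The bounds in the proofs of Lemmas~\ref{LN} and~\ref{LP} give $|\mathcal R|\les N^C\hW^2$ everywhere, and $|\mathcal R|\les\hW^2$ for $\mu\le\mu_0/2$. We claim that, for small $\zeta$,
\begin{equation}\label{R}
|\mathcal R|\les(1+|\sigma|^{3/2}/N)W_1^2 .
\end{equation}
The sources with $|h|\le1$, and the terms quadratic in $\phi$, are $O(W_1^2)$. For the terms linear in $\phi$, we use
$$
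\partial_\phi\mathfrak g=\frac{4N}{\rho+\rho'}\Big(1+\frac{\phi'-\phi}{\rho'-\rho}\Big)\mathfrak g .
$$
By \eqref{gap}, $\int_{|h|\ge1}|A|W_1(\zeta')|h|^{-1}\les W_1$ and $\int|A|W_1(\zeta')\les|\sigma|^{1/2}W_1$. So, up to errors allowed in \eqref{R}, $\mathcal N-\mathcal N^\flat$ equals $2N\phi\,(\mathcal U[q]-\mathsf u(1))$. By Lemma~\ref{LP}$\,i)$ and Cauchy's inequality, the increment of $P$ is $2N\phi P+O(W_1^2)$. Now $\mathcal U[q]-\mathsf u(1)+P=O(W_1)$ by the equation \eqref{Eq2} itself. This proves \eqref{R}.

By \eqref{Hw}, the integral of $|Y\mathcal R|$ beyond the stem is at most a constant times
$$
e^{-N}\int_{\sigma_1}^\infty e^{-ct^2/N}\frac{dt}t+\frac{\kappa^2}{N^2}\int_{\Gamma_+}\big(1+N^{1/2}|\xi|^2\big)e^{-c|\xi|}|d\zeta|+e^{-N}\les e^{-N}.
$$
Here we used that $\Gamma_+$ has length $O(N)$. On the stem, $\mathcal R$ is real and
\begin{equation}\label{Ystem}
Y=Y_0e^{2\sigma}\big(1+o(1)+O(\sigma^2/N)\big).
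\end{equation}
Hence $\IM\int Y\mathcal R\,d\zeta=o(e^{-N}\log N)$.

\smallskip
\emph{Step 4: sources in the past.} Consider $\gamma+\beta l/\rho+P(\rho,\rho)$, together with the part of $\mathcal N^\flat$ due to the auxiliary cone. These functions are holomorphic in the upper half $\rho$-plane, and real on $(-1,1)\setminus\{0\}$. By Proposition~\ref{Padj}$\,i)$, we may extend $\Gamma_+$ to $\rho=0$.

We deform this path as follows. Starting from $\sigma=1$, we turn to the ray $\arg\zeta=-9\pi/16$ and follow it for a small length $\eta_1$. We move horizontally to $\RE\zeta=\eta_2$, where $0<\eta_2\ll\eta_1^2$. We then follow the circle $\mu=e^{-\eta_2}$ to the negative axis, and that axis to $0$. The last piece gives a real contribution.

For small $\zeta$ with $\arg\zeta\in[-9\pi/16,-\pi/2]$, \eqref{Sexp} and \eqref{Eloc} give
$$
N(H-1)+M\RE\mathcal E_\lambda\ge c\Big(|\RE\sigma|+\frac{t^3}{(t+|\sigma|)^2}+\frac{|\sigma|^2}N\Big)-C
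$$
for $t\le cN$. Larger $t$ give exponentially smaller terms. For a source at $\sigma'=-t$ on or near the auxiliary cone, the same bound holds with $M\mathcal E_\lambda$ replaced by $2N\tanh(\tau/2)$. So the integrand is $O(Ne^{-N-c|\sigma|})$ on the ray, and $O(e^{-(1+c)N})$ on the horizontal segment. The latter bound persists on the circle, by \eqref{E} and because $H$ increases with $\arg\rho$. The total contribution to \eqref{pair} is $O(e^{-N})$.

\smallskip
\emph{Step 5: sources on $\Gamma_+$.} For the rest of $\mathcal N^\flat$, we integrate first in $\zeta$. We use the same deformation, now based at $\zeta'$. If $\zeta'$ is not small, we omit the ray and follow $\Gamma_+$ to the circle $\mu=\mu'e^{-\eta_2}$.

The integrand is governed by the exponent $H(\zeta)+2\RE\tanh(\tau/2)$. On the circle, $H$ increases. On the negative axis,
$$
\frac{dH}{d\mu}=k(k+1)^2\le\frac4{(1+\mu)^2}\le\frac{4\mu'}{(\mu+\mu')^2},
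$$
because $(1+k^2)^2\le4k$ for $\sqrt2-1\le k\le1$. So $H+2\frac{\mu'-\mu}{\mu'+\mu}$ increases as $\mu\to0$. By \eqref{Hw}, the sources with $\zeta'$ not small therefore contribute $O(e^{-(1+c)N})$, provided $\eta_2$ is small enough.

For small $\zeta'$, and small $\tau$ in the sector used in Step 4, we have $\IM k(\rho')^2\ge0$ and hence
$$
H(\zeta'+\tau)-H(\zeta')+2\RE\tanh(\tau/2)\ge c(|\RE\tau|+|\tau|^2).
$$
The inner integral is thus $O(|Y(\zeta')|W_1(\zeta')^2)$, with $|Y|$ replaced by its bound $Ne^{-NH}$. As in Step 3, the sources beyond the stem contribute $O(e^{-N})$.

For a source on the stem, set $\psi=-2N\phi$. By dominated convergence, the inner integral is $Y(\zeta')$ times the sum of $o(W_1^2)$ and the nonlinear part, in $(\psi',q')$, of
$$
(1+q')e^{\psi'}\int_1^{\infty e^{-9\pi i/16}}\frac{e^{h-\psi'^2/4h}}{\sqrt{\pi h}}\,dh .
$$
The integral from $0$ to $1$ is real, and the integral from $0$ to infinity equals $-ie^{-i|\psi'|}$. The imaginary part of the displayed expression is therefore $-(1+q')e^{\psi'}\cos\psi'$. Its nonlinear part is $-q'\psi'+O(W_1^3)$.

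Now $\partial_\sigma\psi=2\rho q$. Using \eqref{Ystem} and integrating by parts, we deduce from \eqref{pair} that
\begin{equation}\label{Dform}
\frac{\sqrt\pi+o(1)}{64N^2}D=\frac{Y_0}{2N}\Big(\int_0^{\sigma_1}e^{2\sigma}\psi^2\,d\sigma+o(\log N)\Big).
\end{equation}

\emph{Step 6: the lower bound.} We have $\boldsymbol\rho(k)=\frac2{k+1}-\frac1k$. So on the stem, \eqref{Eq2}, \eqref{ker} and Lemma~\ref{LP}$\,i)$ give
$$
\int_0^\sigma\frac{e^{\sigma'}q(\sigma')}{\sqrt{\pi(\sigma-\sigma')}}\,d\sigma'=a+O(\sigma^{-1/2}),\qquad a\asymp1 .
$$
Let $p=e^\sigma\psi$. Then $2\rho e^\sigma q=\dot p-p$, and $p,\dot p=O((1+\sigma)^{-1/2})$. After an integration by parts, $\dot p$ contributes $O(\sigma^{-1/2})$ to the integral above. Hence $|\int_0^\sigma p(\sigma')(\sigma-\sigma')^{-1/2}d\sigma'|\ge c$ for $C\le\sigma\le\sigma_1$.

By Minkowski's inequality, the operator $p\mapsto\sigma^{-1/2}\int_0^\sigma p(\sigma')(\sigma-\sigma')^{-1/2}d\sigma'$ has norm at most $\pi$ on $L^2(0,\sigma_1)$. Therefore $\int_0^{\sigma_1}p^2\ge c\log N$. By \eqref{Dform}, $D$ has the sign of $Y_0$.
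\end{proof}

\section{Self-similar profiles in finite dimension}\label{S7}

We now fix $M_0$ and show that one of the profiles persists for large $d$. The limit $d\to\infty$ is singular, since $\mathcal M_d$ has order $1$ and $\mathcal M_\infty$ has order $1/2$. It becomes regular for holomorphic functions in a strip, because $r$ does not vanish on the boundary of the strip.

\subsection{Estimates in a strip}
Let $S_\delta=\{|\IM r|<\delta\}$ with $\delta$ small. Set $\Delta(r)=\delta-|\IM r|$ and $\jr=1+|r|$. If $r\in S_\delta$, then $r_\pm\in S_\delta$. For $v=\mathsf f'$ odd and holomorphic in $S_\delta$, define $\mathcal Q_d(v)=\partial_r\mathcal M_d[\mathsf f]$ by differentiating \eqref{Md} under the integral. The profile equation is
\begin{equation}\label{Pd}
rv'=\mathcal Q_d(v).
\end{equation}
Fix $\vartheta\in(1/2,1)$. By the maximum principle, it suffices to estimate $\mathcal Q_d(v)$ for $|r|\ge\delta/2$.

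\begin{lemm}\label{Lstrip}
Assume that $|v|\le L$. Let $\mathfrak o$ be the modulus of continuity of $v$ on $S_\delta\cap\{|r'-r|\le|r|/2\}$. Assume that $\mathfrak o(t)\le Bt^\vartheta$ and $\int_0^{|r|}\mathfrak o(t)\,dt/t\le L$. Let $m(t,r)$ denote the sum in \eqref{Md}. Then, uniformly in $\omega$ and in large $d\le\infty$,
\begin{align*}
\int_0^{|r|/8}|\partial_rm|\frac{dt}t&\les|\omega|^\vartheta B\Delta^{\vartheta-1}+B|r|^{\vartheta-1}+|r|^{-1},\\
|\partial_rm|&\les\big(1+|\omega|B|r|\Delta^{\vartheta-1}\big)/t\qquad(t\ge|r|/8).
\end{align*}
\end{lemm}

\begin{proof}
Let $t\le|r|/8$. Then $r_\pm-r=\pm\omega t+O(t^2/|r|)$ and $\partial_rr_\pm=1+O(t^2/|r|^2)$. With $\mathfrak o_t=\mathfrak o(|\omega|t+Ct^2/|r|)$, this gives
$$
|m|+|z_++z_-|\les|\omega|\mathfrak o_t+t/|r|,\qquad|\partial_rz_\pm|\les\mathfrak o_t/t+t/|r|^2 .
$$
For $t\le\Delta$, we apply Cauchy's inequality to $m$. For $t\ge\Delta$, we use the evenness of $E_d$ to write
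$$
|\partial_rm|\les\sum_\pm|\partial_rz_\pm|+|\omega v'(r)|\min\big(|z_++z_-|,|z_+-z_-|\big),
$$
where $|v'|\les B\Delta^{\vartheta-1}$. Integrating in $t$, and using $1/2<\vartheta<1$, gives the first bound. For $t\ge|r|/8$, we use the same inequality with $|\partial_rz_\pm|\les1/t$ and $|z_+-z_-|\les|r|/t$.
\end{proof}

Let $\mathcal Y$ be the space of odd holomorphic functions in $S_\delta$, with norm $\sup\jr^{1/2}\Delta^{1-\vartheta}|g|$. Let $\mathcal X$ be the space of odd $v$ with $rv'\in\mathcal Y$. Each $v\in\mathcal X$ has a limit $\alpha(v)$ at $+\infty$.

On bounded subsets of $\mathcal X$, the lemma applies with $B\les|r|^{-\vartheta}$. Since $\mathbf E\,\omega^2=1/d$, we get
$$
|\mathcal Q_d(v)|\les d^{-\vartheta/2}\jr^{-\vartheta}\Delta^{\vartheta-1}+\jr^{-1}.
$$
Moreover $\mathcal Q_d(v)\to\mathcal Q_\infty(v)$ on compact subsets of $S_\delta$, uniformly in such $v$. Outside a large compact set, $\jr^{-1}$ is small compared with the weight of $\mathcal Y$. We draw two conclusions. First, $\mathcal Q_\infty\colon\mathcal X\to\mathcal Y$ is compact. Second, $\mathcal Q_d\to\mathcal Q_\infty$ uniformly on bounded sets. These maps are holomorphic, so their differentials converge as well.

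\subsection{Persistence}

\begin{prop}\label{Pprof}
There is $\alpha_*>0$ with $D(\alpha_*)=0$ such that, for large $d$, \eqref{Pd} has a real solution $v_d\in\mathcal X$ which converges to $v_*=\partial_r(F_{\alpha_*}(r^2))$ as $d\to\infty$.
\end{prop}

\begin{proof}
Let $\alpha_*$ be any zero of $D$. By Lemma~\ref{Lout} and Proposition~\ref{Pfix}, $v_*\in\mathcal X$ for small $\delta$.

Let $\mathcal O$ be a small closed disc around $x=0$. Let $\mathcal B$ be the space of continuous functions on $\mathcal O\cup[0,\infty)$ that are holomorphic inside $\mathcal O$ and $o(x^{1/3})$ at infinity. The linearization of \eqref{P} at $F_{\alpha_*}$ maps $\{\psi:\psi,x\psi'\in\mathcal B\}$ to $\mathcal B$. It is a compact perturbation of $2x\partial_x-1$, which has index $-1$, and it is injective by Lemma~\ref{Lout}. Its range is thus the kernel of a real functional $Z\ne0$.

By the mean value formula, the following holds. If two functions close to $F_{\alpha_*}$ have the same $\alpha$, then the difference of their residuals in \eqref{P} is annihilated by a functional close to $Z$.

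We claim that $Z(\chi1_{x\le x_0})\ne0$. Otherwise, the previous observation and Remark~\ref{Rforce} give $Z(\mathsf h1_{x\le x_0})=0$ for every polynomial $\mathsf h$ vanishing at $x_0$. By Mergelyan's theorem, $Z$ then annihilates all functions that vanish for $x\ge x_0$. But every element of $\mathcal B$ agrees on $[x_0,\infty)$ with an element of the range, by solving the linear Volterra equation. So $Z=0$, a contradiction.

Polynomials in $(1+x)^{-1}$ are dense in $\mathcal B$, again by Mergelyan's theorem. Choose $\chi_1=(1+x)^{-j}$ with $Z(\chi_1)\ne0$. Consider the map
$$
(v,D_1)\mapsto\big(rv'-\mathcal Q_\infty(v)-D_1\partial_r\chi_1(r^2),\ \alpha(v)\big)
$$
from $\mathcal X\times\mathbf C$ to $\mathcal Y\times\mathbf C$. Its differential at $(v_*,0)$ has index $0$ and is injective. Solving for the value $(0,\alpha)$, we obtain an analytic function $D_1(\alpha)$ near $\alpha_*$. Comparing this solution with that of \eqref{PD}, we find $D_1=c(\alpha)D$, where $c(\alpha)\to2Z(\chi1_{x\le x_0})/Z(\chi_1)\ne0$.

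Since $D$ does not vanish identically, its zeros are therefore isolated. By Proposition~\ref{Psign}, we may choose $\alpha_*$ so that $D$, and hence $D_1$, changes sign there. For large $d$, the implicit function theorem gives solutions of the same problem with $\mathcal Q_d$ in place of $\mathcal Q_\infty$. Their defects are continuous in $\alpha$ and converge uniformly to $D_1$. So they vanish at some $\alpha_d\to\alpha_*$.
\end{proof}

\section{Decaying initial data}\label{S8}

In this section we prove Theorem~\ref{T1}. Decreasing $\delta$, we may assume $|v_d'|\les\jr^{-3/2}$ on $S_\delta$, uniformly in $d$.

We look for a solution blowing up at $t=0$. Write $t=-e^{-s}$ and $f=e^{-s}\mathsf f(s,r)$, with $r=e^s|X|/\sqrt{2d}$. The equation for $v=\partial_r\mathsf f$ is
\begin{equation}\label{dyn}
(\partial_s+r\partial_r)v=\mathcal Q_d(v).
\end{equation}
For $\vartheta\in(1/2,1)$ and $\psi$ odd and holomorphic in $S_\delta$, set $\gamma=\vartheta-1/2$ and
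$$
\|\psi\|_\vartheta=\sup_{r,r'\in S_\delta}\big(\jr+\langle r'\rangle\big)^{1/2}\frac{|\psi(r)-\psi(r')|}{|r-r'|^\vartheta}.
$$
Then $|\psi|\les\|\psi\|_\vartheta\jr^\gamma$.

\subsection{The linearized equation}
Let $\mathcal A$ be the differential of $\mathcal Q_\infty$ at $v_*$. The integrand $m(t,r)$ only involves points of modulus $O(\jr+t)$. So Lemma~\ref{Lstrip} applies to $v_*+\varsigma\psi$ for $|\varsigma|\le\|\psi\|_\vartheta^{-1}(\jr+t)^{-\gamma}$. Cauchy's inequality in $\varsigma$ then gives
\begin{equation}\label{A}
|\mathcal A\psi|\les\|\psi\|_\vartheta\jr^{\gamma-1}\qquad\text{for every }\vartheta\in(1/2,1).
\end{equation}
In particular, $\mathcal A$ maps bounded, locally uniformly convergent sequences to sequences that converge in $\mathcal Y$.

Define $\mathcal K(\sigma)g=\mathcal A[g(e^{-\sigma}\cdot)]$ for $\sigma>0$. These are compact operators on $\mathcal Y$, norm continuous in $\sigma$. If $\|g\|_{\mathcal Y}\le1$, then $\|g(e^{-\sigma}\cdot)\|_{\vartheta'}$ is $O(\sigma^{\vartheta-\vartheta'-1})$ for $\sigma\le1$, and $O(e^{-(\vartheta'-1/2)\sigma})$ for $\sigma\ge1$. We use \eqref{A} with $\vartheta'<\vartheta$ in the first range and $\vartheta'$ close to $1$ in the second. It follows that $e^{\gamma'\sigma}\|\mathcal K(\sigma)\|$ is integrable for each $\gamma'<1/2$.

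By the analytic Fredholm theorem, $1-\widehat{\mathcal K}(\lambda)$ is invertible for $\RE\lambda>-1/2$, outside a discrete set. This set does not depend on $\vartheta$, since null vectors are $O(\jr^{-1/2})$. We fix $\vartheta$ so that the line $\RE\lambda=-\gamma$ avoids it.

We use Wiener's lemma in its operator-valued form \cite{BP}: if an integrable kernel $\mathsf k$ is such that $1-\hat{\mathsf k}$ is invertible at every real frequency, then $(1-\mathsf k*)^{-1}=1+\mathsf k_1*$ with $\mathsf k_1$ integrable. Hence $1-\mathcal K*$ is invertible on the space of functions $g\colon\R\to\mathcal Y$ with norm $\sup_se^{\gamma s}\|g(s)\|_{\mathcal Y}$. Let $\mathbf B$ be the set of functions in the unit ball of this space that are real on the real axis.

\subsection{The nonlinear problem}
For $g\in\mathbf B$, set
$$
\psi_g(s,r)=\int_0^\infty g(s-\sigma,e^{-\sigma}r)\,d\sigma .
$$
Then $(\partial_s+r\partial_r)\psi_g=g$ and $\mathcal A\psi_g=\mathcal K*g$. We have $\|\psi_g(s)\|_\vartheta\les e^{-\gamma s}$. To see this, split the integral at $e^\sigma-1=|r-r'|$, and use Cauchy's inequality on the second part, noting that $\Delta(e^{-\sigma}r)\ge\delta(1-e^{-\sigma})$.

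Let $s_0$ be large. Define the initial datum
$$
\mathsf f_0(r)=\exp(-r^2e^{-2s_0})\int_0^r\big(v_d+\psi_g(s_0)\big),
$$
and, for $s\ge s_0$,
$$
v=v_d+\psi_g+\psi_c,\qquad\psi_c(s,r)=\big(\mathsf f_0'-v_d-\psi_g(s_0)\big)(re^{s_0-s}).
$$
Then $v(s_0)=\mathsf f_0'$, and \eqref{dyn} is equivalent to $g=\mathcal Q_d(v)-\mathcal Q_d(v_d)$ for $s\ge s_0$.

We have $\|\psi_c(s)\|_\vartheta\les e^{-\gamma s}$, and $|\psi_c|\les(|r|e^{-s})^2$ for $|r|\le e^s$. Moreover
$$
v=v_d(r)-v_d(re^{s_0-s})+\mathsf f_0'(re^{s_0-s})+\int_0^{s-s_0}g(s-\sigma,e^{-\sigma}r)\,d\sigma,
$$
which shows that
\begin{equation}\label{vb}
|v(s,r)|\les(1+|r|e^{-s})^{-1/2}.
\end{equation}
All these constants are independent of $d$, $s_0$ and $g$. We claim that
\begin{equation}\label{diff}
|\mathcal Q_d(v)-\mathcal Q_d(v_d)|\les e^{-\gamma s}\big(d^{-\vartheta/2}\jr^{-1/2}\Delta^{\vartheta-1}+\jr^{\gamma-1}\big).
\end{equation}
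For $|r|\ge e^s$, apply Lemma~\ref{Lstrip} to each term, with $B\les e^{-\gamma s}|r|^{-1/2}$. The integral condition holds because $\mathfrak o(t)\les\min\big((te^{-s})^\gamma,(|r|e^{-s})^{-1/2}\big)$. For $|r|\le e^s$ and $t\le e^s$, apply the lemma to $v_d+\varsigma(v-v_d)$, with $|\varsigma|\les(e^s/(\jr+t))^\gamma$, and use Cauchy's inequality. For $t\ge e^s$, bound each term directly. This proves \eqref{diff}.

Consider the remainder
$$
\mathcal R(g)=1_{s\ge s_0}\big(\mathcal Q_d(v)-\mathcal Q_d(v_d)-\mathcal A\psi_g\big).
$$
By Taylor's formula and dominated convergence in $t$, $e^{\gamma s}\mathcal R(g)$ tends to $0$ on compact subsets of $S_\delta$ as $d,s_0\to\infty$, uniformly in $s$ and $g$. By \eqref{A} and \eqref{diff}, it then tends to $0$ in $\mathcal Y$. So, for $d$ and $s_0$ large, $g\mapsto(1-\mathcal K*)^{-1}\mathcal R(g)$ maps $\mathbf B$ into itself.

The set $\mathbf B$ is convex, and it is compact and metrizable for the topology of distributions on $\R\times S_\delta$. If $g_j\to g$ in this topology, then $\psi_{g_j}(s)\to\psi_g(s)$ locally uniformly for each $s$. The same then holds for $\mathcal R(g_j)(s)$, and $\mathcal K*\mathcal R(g_j)(s)$ converges in $\mathcal Y$. The map is thus continuous. The Schauder--Tychonoff theorem gives a fixed point, and hence a solution of \eqref{dyn}.

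\subsection{End of the proof}
Fix such $d$ and $s_0$. By \eqref{vb}, the integral in \eqref{M} converges and is bounded on compact time intervals. Choosing the additive function of time suitably, we obtain a solution $f$ of \eqref{M} on $[-e^{-s_0},0)$, with Schwartz initial data. On compact time intervals, $f$ and all its derivatives are bounded, by analyticity in the strip.

We next check decay. Equation \eqref{M} can be read as a linear equation for $f$, with a nonnegative kernel bounded by $C|Y|^{-d-1}$ and a bounded drift. The function $Ce^{Ct}(1+|X|^2)^{-(d+1)/2}$ is a supersolution. The comparison principle gives $f(t)\in L^1$. Interpolating with the bounded derivatives, we get $f\in C^1([-e^{-s_0},0);H^\infty)$.

By \eqref{vb}, $|\nabla f|=|v|/\sqrt{2d}\le L/\sqrt d$, with $L$ independent of $d$. Since $\|v-v_d\|_\vartheta\les e^{-\gamma s}$, the function $v$ converges to $v_d$ locally uniformly, and $\partial_rv-v_d'=O(e^{-\gamma s})$ uniformly on the real axis. The function $v_d$ is not constant, because it is odd and $\alpha(v_d)>0$. Hence $\|\nabla^2f(t)\|_{L^\infty}\asymp1/|t|$. A rescaling and a translation in time give Theorem~\ref{T1}, with $\mathsf F_d(X)=\int_0^{|X|/\sqrt{2d}}v_d$. \qed

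\end{document}
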